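\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sel}{Sel}
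\DeclareMathOperator{\ord}{ord}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sh}{\mathord}{mcy}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Supersingular primes and plectic Heegner classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G05, 11G18, 11G40, 11R23}

\begin{abstract}
Let $E$ be a modular elliptic curve over a totally real field and $K$ a quadratic CM extension. We show that a prime of degree one above $p$ which is inert in $K$ and supersingular for $E$ behaves like a Kolyvagin prime modulo every power of $p$. Any $t$ such primes therefore produce a global class $\cQ\in\HH^1(K,T_p(E))$, a counterpart of mock plectic invariants at primes of good reduction. We prove that $\cQ$ vanishes when the $p$-Selmer rank exceeds $2t+1$, and we compute it up to a unit when the rank equals $2t+1$, in terms of the Shafarevich--Tate group and a determinant of $p$-adic logarithms. Over $\Q$ this gives a criterion for Selmer rank three which involves no $p$-adic heights.
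\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article develops a plectic theory of Heegner points at primes of \emph{good} reduction. The plectic points of \cite{FG1}, the mock plectic invariants of \cite{DF,FG2} and the classes of \cite{For} all come from primes of multiplicative reduction, through the Steinberg representation and Tate's uniformization. Each such prime is expected to account for one unit of rank, and Fornea--Gehrmann \cite{FG2} proved that a mock plectic invariant which is a non-zero Selmer class forces Selmer rank two. We find that a supersingular prime accounts for \emph{two} units of rank, and we prove an exact formula for the resulting classes in every odd rank.

\begin{assumptions}\label{ass}
Let $F$ be a totally real field, $K/F$ a quadratic CM extension, $E_{/F}$ a modular elliptic curve of conductor $\fN$, and $S$ a non-empty set of primes of $F$ above a prime $p\ge5$. Suppose that
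\begin{itemize}
\item every $\p\in S$ satisfies $F_\p=\Q_p$, is inert in $K$, and is a prime of good supersingular reduction for $E$.
\end{itemize}
So that Heegner points are available, we ask that
\begin{itemize}
\item $\fN=\fN^+\fN^-$, where the primes dividing $\fN^+$ split in $K$, and $\fN^-$ is a square-free product of inert primes whose number has the parity of $[F:\Q]-1$.
\end{itemize}
To simplify the structure of ring class fields, we also suppose that
\begin{itemize}
\item the roots of unity of $K$ are $\pm1$, and some prime not dividing $2p$ ramifies in $K/F$.
\end{itemize}
\end{assumptions}

In the first part of the article we attach to every subset $\Sigma\subseteq S$ a class
\[
\cQ_\Sigma\in\HH^1(K,T),\qquad T:=T_p(E),
\]
defined as a limit of derivatives of Heegner points of $p$-power conductor (Definition \ref{defQ}). The class $\cQ_\emptyset$ is the usual Heegner point. For $F=\Q$ and $\Sigma=\{p\}$, one may think of $\cQ_\Sigma$ as what remains of the plus Heegner class at the trivial character once its extra zero is removed. Bertolini--Longo--Venerucci pointed out that zero and asked for it to be investigated (see the introduction of \cite{BLV}, and also \cite{LZ}).

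In the second part we prove that the primes of $S$ can be adjoined to Kolyvagin's auxiliary primes. The key step is a reciprocity law at $p$ (Theorem \ref{local}). Because $a_\p(E)=0$, the trace relations do not link Heegner points of even and odd level. We link them by a Frobenius congruence, and combine this with Rubin's conjecture on local units \cite{Rub}, proved by Burungale--Kobayashi--Ota \cite{BKO1}, whose proof also uses CM points of $p$-power conductor. The separation of even and odd levels comes from signed Iwasawa theory \cite{Rub,Kob,DI,BBL}. The global argument is a variant of the rigidity of Kolyvagin systems \cite{Kol,MR1,How,Zan}, and describing Selmer groups by alternating matrices is in the spirit of \cite{MR2}.

To state the results, let $\tau$ generate $\Gal(K/F)$, let $r$ be the $\Z_p$-rank of the Selmer group $\HH^1_f(K,T)$, and let $r^\pm$ be the ranks of its $\tau$-eigenspaces. Write $\Sh$ for the quotient of $\Sh(E/K)[p^\infty]$ by its maximal divisible subgroup. When $\#\Sigma=t$, localization at $\Sigma$ defines a regulator (see \eqref{reg})
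\[
\Reg_\Sigma\colon{\textstyle\bigwedge^{2t+1}}\HH^1_f(K,T)\longrightarrow\HH^1_f(K,T).
\]
Finally, $\delta\in\Z_{\ge0}\cup\{\infty\}$ denotes the divisibility index of Kolyvagin's classical system (Definition \ref{defdelta}), and $p^\infty:=0$. The index does not depend on $\Sigma$, and Kolyvagin's conjecture is the assertion $\delta<\infty$. Under Assumptions \ref{ass}, and with no further hypothesis on the Galois image, we prove:

\begin{theorem}\label{thmA}
Let $\Sigma\subseteq S$ have $t$ elements.
\begin{enumerate}
\item[(a)] $\cQ_\Sigma$ belongs to $\HH^1_f(K,T)$ if and only if $\loc_\p\cQ_{\Sigma\setminus\{\p\}}=0$ for every $\p\in\Sigma$.
\item[(b)] If $\cQ_\Sigma\neq0$, then $\delta<\infty$, the rank $r$ is odd, and $\max\{r^\pm\}\le t+1$. In particular $r\le 2t+1$.
\item[(c)] If $r=2t+1$ and $b_0,\dots,b_{2t}$ is a basis of $\HH^1_f(K,T)$, then for some $u\in\Z_p^\times$
\[
\cQ_\Sigma=u\cdot p^\delta\cdot\sqrt{\#\Sh}\cdot\Reg_\Sigma(b_0\wedge\dots\wedge b_{2t}).
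\]
\end{enumerate}
\end{theorem}

Over $\Q$, Sweeting \cite[Theorem A]{Swe} has proved Kolyvagin's conjecture in our setting whenever
\begin{equation}\label{sw}\tag{$*$}
E\text{ has a prime of multiplicative reduction and }G_\Q\to\mathrm{GL}(E[p])\text{ is surjective.}
\end{equation}
This yields a converse as well.

\begin{theorem}\label{thmB}
Let $F=\Q$, $K=\Q(\sqrt{D})$ with $D$ its discriminant, and $\cQ_K:=\cQ_{\{p\}}$. Then $\cQ_K$ is a Selmer class if and only if $L'(E/K,1)=0$. In that case
\[
\cQ_K\neq0\quad\Longrightarrow\quad r=3\ \text{ and }\ \loc_p\colon\HH^1_f(K,T)\to\HH^1_f(K_p,T)\text{ has finite cokernel},
\]
and under \eqref{sw} the reverse implication holds too.
\end{theorem}

\begin{corollary}\label{corC}
Let $F=\Q$ and assume \eqref{sw}. Suppose that one $\tau$-eigenspace of $E(K)$ has rank at least two and the other has rank at least one. Then $\cQ_K\neq0$ if and only if $E(K)$ has rank three and $\Sh(E/K)[p^\infty]$ is finite. In that case, if $\{P_1,P_2\}$ and $\{P_3\}$ are bases of the eigenspaces modulo torsion, there is $u\in\Z_p^\times$ with
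\[
\cQ_K=u\cdot p^{\delta}\sqrt{\#\Sh(E/K)[p^\infty]}\cdot\frac{\log(P_3)}{p^2\sqrt D}\cdot\big(\log(P_2)\,P_1-\log(P_1)\,P_2\big),
\]
where $\log\colon E(K_p)\to K_p$ is the logarithm attached to a N\'eron differential.
\end{corollary}

Derived Heegner points in rank three have been studied since \cite{Dar,BD}. Their predicted values involve height pairings, whose non-degeneracy is open. The formula above involves only logarithms, so its non-vanishing is automatic. In this respect it is closer to the results of Castella--Hsieh \cite{CH} on generalized Kato classes, which concern ordinary primes and rank two.

\begin{remark}
Theorem \ref{thmA} gives supersingular analogues, for Selmer groups, of the two conjectures of \cite{FG2}. It does not settle those conjectures, which concern multiplicative primes and Mordell--Weil groups. We construct no rational points and we do not determine the unit $u$. For $F\neq\Q$, deducing the non-vanishing of $\cQ_\Sigma$ from (c) requires Kolyvagin's conjecture, which we do not prove.
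\end{remark}

\begin{example}
The curve $E\colon y^2+y=x^3-x$ of conductor $37$ has a rational point of infinite order and is supersingular at $p=17$. Condition \eqref{sw} holds by \cite[Theorem 4]{Maz}. In $K=\Q(\sqrt{-95})$ the prime $37$ splits and $17$ is inert. The group $E(K)^-$ has no $2$-torsion and contains points with $x=-3$ and $x=4/5$. They are independent modulo $2$: the first has non-zero reduction at the prime above $19$, where $E(K)^-$ reduces to $2$-torsion, and only the second lies off the identity component of the real points of the twist. Hence $\cQ_K\neq0$ exactly when $E(K)$ has rank three and $\Sh(E/K)[17^\infty]$ is finite.
\end{example}

\section{Supersingular plectic classes}

\subsection{CM points on Shimura curves}

\subsubsection{Ring class fields.}
The letter $\fc$ always denotes an ideal of $\cO_F$ whose prime factors are inert in $K$ and do not divide $\fN$. Put $\cO_\fc:=\cO_F+\fc\cO_K$ and let $K[\fc]/K$ be the abelian extension with group $\widehat K^\times/K^\times\widehat F^\times\widehat\cO_\fc^\times$. An inert prime not dividing $\fc$ splits completely in $K[\fc]/K$.

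\begin{lemma}\label{basic}
\begin{enumerate}
\item[(i)] $\Gal(K[\fc]/K[1])=\prod_{\q\mid\fc}\cO_{K,\q}^\times/\cO_{\fc,\q}^\times$, and the factor at $\q$ is both the inertia group and the decomposition group of $\q$ in $K[\fc]/K$.
\item[(ii)] The $G_K$-module $E[p]$ is absolutely irreducible, and some element of $G_K$ acts on $T$ as $-1$. In particular, $E$ has no $p$-torsion over abelian extensions of $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) it suffices to see that $K^\times\cap\widehat F^\times\widehat\cO_K^\times=F^\times$. If $x$ lies in this intersection, then $x/\tau x$ is a root of unity. Were it $-1$, then $K=F(x)$ and $x^2\in F$ would have even valuation everywhere, so no odd prime would ramify in $K/F$.

For $\p\in S$ we have $a_\p(E)=0$, so the formal group of $E$ over $K_\p$ is the Lubin--Tate group of parameter $-p$. Inertia at $\p$ therefore acts on $T$ through the full group $\Z_{p^2}^\times$. Thus $E[p]$ is irreducible, and absolutely irreducible over $F$ because complex conjugation has the eigenvalues $1$ and $-1$. Finally $K\not\subseteq F(E[p^\infty])$, since a prime not dividing $p\fN$ ramifies in $K$. So $G_K$ and $G_F$ have the same image.
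\end{proof}

\subsubsection{Heegner points.}
Let $B/F$ be a quaternion algebra of discriminant $\fN^-$ which is split at exactly one real place, $\mathcal R\subseteq B$ an Eichler order of level $\fN^+$, and $X_{/F}$ the proper Shimura curve of level $\widehat F^\times\widehat{\mathcal R}^\times$. By modularity there is a non-constant $F$-morphism $\varphi\colon X\to E$ with $\varphi(T_\q x)=a_\q(E)\varphi(x)$ for all $\q\nmid\fN$. We fix a standard family of CM points $x(\fc)\in X(K[\fc])$, which satisfies the equalities of divisors
\begin{equation}\label{trace}
\Tr_{K[\fc\q]/K[\fc]}\,[x(\fc\q)]=\begin{cases}T_\q[x(\fc)]&\text{if }\q\nmid\fc,\\ T_\q[x(\fc)]-[x(\fc/\q)]&\text{if }\q\mid\fc\end{cases}
\end{equation}
(see \cite{Zha,Nek} and \cite[Section 6]{CV}). Set $y(\fc):=\varphi(x(\fc))$.

\subsubsection{A Frobenius congruence.}
At a prime $\q\nmid\fN$ the curve $X$ has a smooth proper model $\mathcal X$. The Eichler--Shimura relation states that the closure of $T_\q$ in $\mathcal X\times\mathcal X$ has as special fibre the sum of the graph of the Frobenius morphism $\Fr$ and its transpose (\cite[Section 10.3]{Car}, \cite[Section 1]{Nek}). Valuations above $p$ are normalized by $\ord_p(p)=1$.

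\begin{lemma}\label{cong}
Let $\q\nmid\fc\fN$ be inert, $g\in\Gal(K^{\mathrm{ab}}/K)$, and view $y_j:=g\cdot y(\fc\q^j)$ in $E(\overline K_\q)$. Then $y_1\equiv\Fr(y_0)$ modulo the maximal ideal. If $\q\in S$, then moreover
\[
\Fr(y_{j+1})\equiv y_j\pmod{p^{p/(p+1)}}\qquad\text{for all }j\ge0.
\]
\end{lemma}
\begin{proof}
By the N\'eron property $\varphi$ extends to $\mathcal X$, and its reduction commutes with $\Fr$. So it is enough to treat the points $x_j:=g\cdot x(\fc\q^j)$. For any integral point $x$ of $\mathcal X$ we have the congruence of relative Cartier divisors
\[
T_\q[x]\equiv[\Fr x]+\Fr^*[x]\pmod\q.
\]
As $x_0\in X(K_\q)$, its reduction is fixed by $\Fr^2$, and so $T_\q[x_0]\equiv(N\q+1)[\Fr x_0]\pmod\q$. The point $x_1$ lies on $T_\q[x_0]$, which proves the first claim.

For $\q\in S$ the same congruence shows that $x_1\equiv\Fr x_0$ modulo $p^{1/(p+1)}$. Hence $\Fr x_1\equiv x_0$ modulo $p^{p/(p+1)}$. Work modulo this ideal, and suppose that $\Fr x_j\equiv x_{j-1}$. Cancelling $[x_{j-1}]$ in \eqref{trace} gives $\Tr[x_{j+1}]\equiv\Fr^*[x_j]$. Thus $x_{j+1}$ lies on $\Fr^*[x_j]$, which means that $\Fr x_{j+1}\equiv x_j$.
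\end{proof}

\subsection{Construction}

\subsubsection{Derivative operators.}
Fix $k\ge1$ and set $R:=\Z/p^k\Z$. Let $\cL_k$ be the set of inert primes $\fl\nmid p\fN$ such that $p^k$ divides both $N\fl+1$ and $a_\fl(E)$. For such a prime choose a generator $\sigma_\fl$ of $\cO_{K,\fl}^\times/\cO_{\fl,\fl}^\times$ and put $D_\fl:=\sum_{i=1}^{N\fl}i\sigma_\fl^i$, so that
\begin{equation}\label{tameD}
(\sigma_\fl-1)D_\fl=N\fl+1-\Tr.
\end{equation}
For the primes of $S$ we use the following polynomials in a variable $\gamma$:
\begin{equation}\label{polys}
\nu_j:=\sum_{i=0}^{p-1}\gamma^{ip^{j-1}},\qquad \omega_k:=\nu_2\nu_4\cdots\nu_{2k},\qquad \partial_k:=(-1)^k\,\frac{\omega_k-p^k}{\gamma-1}\in\Z[\gamma].
\end{equation}
For $\p\in S$ write $K_\p^\times/F_\p^\times=\Delta_\p\times\Gamma_\p$ with $\#\Delta_\p=p+1$ and $\Gamma_\p\cong\Z_p$. Fix a generator $\gamma_\p$ of $\Gamma_\p$, let $N_\p$ be the sum of the elements of $\Delta_\p$, and put $D_\p:=\partial_k(\gamma_\p)N_\p$. If $\p\nmid\fc$, then by \eqref{trace} the points $z_m:=N_\p\,y(\fc\p^{m+1})$, for $m\ge-1$, satisfy
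\begin{equation}\label{zrel}
z_0=0,\qquad\nu_{m+2}\,z_{m+2}=-z_m.
\end{equation}
Consequently $\omega_kz_{2k}=0$, and
\begin{equation}\label{wildD}
(\gamma_\p-1)\,\partial_kz_{2k}=-(-p)^kz_{2k}.
\end{equation}

\subsubsection{Image in Galois cohomology.}
Put $\cP_k:=\cL_k\cup S$. For a finite subset $n\subseteq\cP_k$ define
\[
\fc(n):=\prod_{\fl\in n\cap\cL_k}\fl\prod_{\p\in n\cap S}\p^{2k+1},\qquad
P_n:=\sum_s s\Big(\prod_{\q\in n}D_\q\Big)y(\fc(n)),
\]
where $s$ runs over fixed lifts to $K^{\mathrm{ab}}$ of the elements of $\Gal(K[1]/K)$. Let $Y_n$ be the group generated by the conjugates over $K$ of the points $y(\fc)$ with $\fc\mid\fc(n)$. Equations \eqref{trace}, \eqref{tameD} and \eqref{wildD} show that $(g-1)P_n\in p^kY_n$ for all $g\in G_K$. By Lemma \ref{basic}(ii) there is then a unique class
\[
\kappa_n\in\HH^1(K,E[p^k])
\]
which restricts to the Kummer image of $P_n$. It is represented by the cocycle
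\begin{equation}\label{cocycle}
g\longmapsto(g-1)\frac{P_n}{p^k}-\frac{(g-1)P_n}{p^k},
\end{equation}
where the last term is the unique $p^k$-th root in $Y_n$. For $n\subseteq\cL_k$ these are Kolyvagin's classes.

Since $\partial_{k+1}\equiv-\partial_k\nu_{2k+2}\pmod{p^k}$, relation \eqref{zrel} gives $\partial_{k+1}z_{2k+2}\equiv\partial_kz_{2k}\pmod{p^k}$. Hence the classes $\kappa_n$ are compatible as $k$ varies.

\begin{definition}\label{defQ}
The plectic class attached to $\Sigma\subseteq S$ is $\cQ_\Sigma:=\varprojlim_k\kappa_\Sigma\in\HH^1(K,T)$.
\end{definition}

\begin{remark}
The class $\cQ_\Sigma$ is non-zero precisely when, for some $k$, the point $P_\Sigma$ is not divisible by $p^k$ in $E(K[\fc(\Sigma)])$. Its non-vanishing can therefore be certified by a finite computation.
\end{remark}

\subsection{Regulators}
If $\#\Sigma=t$, the module $\bigoplus_{\p\in\Sigma}\HH^1_f(K_\p,T)$ is free of rank $2t$ over $\Z_p$. Indeed, the logarithm identifies each summand with $p\Z_{p^2}$. After choosing a basis we set
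\begin{equation}\label{reg}
\Reg_\Sigma(b_0\wedge\dots\wedge b_{2t}):=\sum_{i=0}^{2t}(-1)^i\det\big(\loc_\Sigma b_j\big)_{j\neq i}\cdot b_i.
\end{equation}
When $r=2t+1$, this map is non-zero if and only if $\loc_\Sigma$ has finite cokernel.

\section{Kolyvagin systems and Iwasawa theory}

\subsection{Selmer groups}
For $\q\in\cP_k$ the local Tate pairing on $\HH^1(K_\q,E[p^k])$ is perfect, symmetric and $\tau$-invariant. We will use a decomposition and an isomorphism
\begin{equation}\label{locdec}
\HH^1(K_\q,E[p^k])=\HH^1_f\oplus\HH^1_{\mathrm{tr}},\qquad\phi_\q\colon\HH^1_f\xrightarrow{\ \sim\ }\HH^1_{\mathrm{tr}},
\end{equation}
with the following properties. The first summand is the Kummer image. Both summands are isotropic and $\tau$-stable, with eigenspaces free of rank one over $R$. Finally, $\phi_\q\tau=-\tau\phi_\q$.

For $\q=\fl\in\cL_k$ this is classical (\cite{Gro}, \cite[Section 1]{How}). One takes $\HH^1_{\mathrm{tr}}:=\Hom(\langle\sigma_\fl\rangle,E[p^k])$, and for $y\in E(K_\fl)$ one lets $\phi_\fl(y)(\sigma_\fl)$ be the torsion point with reduction
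\begin{equation}\label{tamephi}
\Big(\frac{a_\fl(E)}{p^k}-\frac{N\fl+1}{p^k}\Fr\Big)\bar y.
\end{equation}
For $\q\in S$ the data \eqref{locdec} are constructed in Theorem \ref{local}.

For a finite set $n\subseteq\cP_k$, let $\cS(n)\subseteq\HH^1(K,E[p^k])$ consist of the classes which lie in $\HH^1_{\mathrm{tr}}$ at the primes of $n$ and in the Kummer image elsewhere. Write $\cS^\pm(n)$ for its eigenspaces, $r^\pm(n):=\dim_{\F_p}\cS^\pm(n)[p]$, and $\sd$ for symmetric difference. The group $\cS(n)[p]$ is identified with the analogous Selmer group for $k=1$, compatibly with localization at $\cP_k$.

Poitou--Tate duality has the following consequence. If the conditions defining $\cS^\epsilon(n)$ are removed at a finite set $J\subseteq\cP_k$, then the image of the resulting group in $\bigoplus_{\q\in J}\HH^1(K_\q,E[p^k])^\epsilon$ is its own orthogonal complement. A hyperbolic plane over $\F_p$ has only two isotropic lines, so
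\begin{equation}\label{step}
r^\epsilon(n\sd\q)=\begin{cases}r^\epsilon(n)-1&\text{if }\loc_\q\cS^\epsilon(n)[p]\neq0,\\ r^\epsilon(n)+1&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}[cf.\ \cite{McC}]\label{cheb}
Let $M^\pm\subseteq\HH^1(K,E[p^k])^\pm$ be finite subgroups and $\lambda^\pm\colon M^\pm\to R$ homomorphisms. For infinitely many $\fl\in\cL_k$ the map $\loc_\fl$ sends $M^\pm$ to $(\HH^1_f)^\pm$ and equals $\lambda^\pm$ in a suitable basis.
\end{lemma}
\begin{proof}
Put $M:=M^+\oplus M^-$, $L:=K(E[p^k])$ and $G:=\Gal(L/K)$. As $-1\in G$, restriction to $L$ is injective on $M$. Absolute irreducibility makes $R[G]\to\End(E[p^k])$ surjective. The image of $G_L$ in $\Hom(M,R)\otimes E[p^k]$ is thus of the form $M'\otimes E[p^k]$, and injectivity forces $M'=\Hom(M,R)$.

Lift $\tau$ to a complex conjugation, with eigenbasis $e^\pm$ of $E[p^k]$. Choose $g\in G_L$ with $c(g)=\frac12\lambda^\pm(c)e^\pm$ for all $c\in M^\pm$. Then $c((\tau g)^2)=\lambda^\pm(c)e^\pm$. Any large prime with Frobenius $\tau g$ in the extension of $L$ cut out by $M$ has the required property.
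\end{proof}

\subsubsection{Pfaffians.}
Fix a sign $\epsilon$. By \eqref{step} and Lemma \ref{cheb} there is a finite set $a\subseteq\cL_k$ with $\cS^\epsilon(a)=0$. For $\q\in\cP_k$, let $u_\q$ be a basis of the local condition defining $\cS^\epsilon(a)$, and let $u'_\q$ be the dual basis of the other line in the $\epsilon$-part of \eqref{locdec}. By duality, the group obtained from $\cS^\epsilon(a)$ by removing the conditions at $J$ projects isomorphically onto $\bigoplus_{\q\in J}Ru'_\q$. It therefore has a basis $(x_\q)_{\q\in J}$, with $x_\q$ independent of $J$, such that
\[
\loc_\fr x_\q=A_{\fr\q}u_\fr\quad(\fr\neq\q),\qquad\loc_\q x_\q=A_{\q\q}u_\q+u'_\q.
\]
Global reciprocity shows that $A$ is alternating. Taking $J=n\sd a$, we find that $\cS^\epsilon(n)$ is the kernel of the principal submatrix $A_J$. In particular $r^\epsilon(n)\equiv\#J\pmod2$. According as $J=\{\q_1,\q_2,\dots\}$ has even or odd size, define
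\[
s^\epsilon(n):=\Pf(A_J)\in R,\qquad c^\epsilon(n):=\sum_i(-1)^i\Pf(A_{J\setminus\q_i})\,x_{\q_i}\in\cS^\epsilon(n).
\]
If $r^\epsilon(n)=0$, then $s^\epsilon(n)$ is a unit. If $r^\epsilon(n)=1$, then $\cS^\epsilon(n)$ is free with basis $c^\epsilon(n)$. Expanding a Pfaffian along a row shows that $\loc_\q c^\epsilon(n)$ is $s^\epsilon(n\sd\q)$ times a basis vector, for every $\q\in\cP_k$.

By \eqref{step}, the parity of $r^+(n)+r^-(n)$ does not depend on $n$. When it is odd, let $\epsilon(n)$ be the sign for which $r^{\epsilon(n)}(n)$ is odd, and put
\[
\mu_n:=s^{-\epsilon(n)}(n)\cdot c^{\epsilon(n)}(n).
\]
With $\epsilon=\epsilon(n)$, both $\loc_\q\mu_n$ and $\loc_\q\mu_{n\sd\q}$ are $s^{-\epsilon}(n)s^{\epsilon}(n\sd\q)$ times a basis vector. Hence
\begin{equation}\label{muorder}
\loc_\q\mu_n\ \text{ and }\ \loc_\q\mu_{n\sd\q}\ \text{ have the same order.}
\end{equation}

\begin{lemma}\label{pfaff}
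Suppose that $p^{k-1}$ kills $\Sh$. Then $r^\pm(\emptyset)\equiv r^\pm\pmod2$. Suppose further that $r$ is odd, and let $\Sigma\subseteq S$ have $t$ elements. If $\max\{r^\pm\}>t+1$, then $\mu_\Sigma=0$. If $r=2t+1$, then $\mu_\Sigma$ is a unit multiple of the reduction of $\sqrt{\#\Sh}\cdot\Reg_\Sigma(b_0\wedge\dots\wedge b_{2t})$.
\end{lemma}
\begin{proof}
Fix $\epsilon$. A basis of $\HH^1_f(K,T)^\epsilon$ spans a free submodule of $\cS^\epsilon(\emptyset)=\ker A_a$ with quotient $\Sh^\epsilon$. Complete it to a basis of $\bigoplus_{\q\in a}Rx_\q$ and append the $x_\p$ for $\p\in\Sigma$. The matrix $A_{a\cup\Sigma}$ becomes
\[
\begin{pmatrix}0&0&-{}^{t}C\\0&B&*\\C&*&*\end{pmatrix}.
\]
Here $\ker B\cong\Sh^\epsilon$, and $C$ is the $t\times r^\epsilon$ matrix of $\loc_\Sigma$ on $\HH^1_f(K,T)^\epsilon$. The normal form of alternating matrices shows that $B$ has even size and that $\Pf(B)$ is a unit times $\sqrt{\#\Sh^\epsilon}$. This proves the first claim.

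In a non-zero term of the Pfaffian, each of the first $r^\epsilon$ indices is paired with one of the last $t$. So $s^\epsilon(\Sigma)$, when defined, vanishes if $r^\epsilon>t$, and is a unit times $\Pf(B)\det(C)$ if $r^\epsilon=t$. The value of a linear form on $c^\epsilon(\Sigma)$ is, up to a fixed sign, the Pfaffian of $A_{a\cup\Sigma}$ bordered by that form. So $c^\epsilon(\Sigma)$, when defined, vanishes if $r^\epsilon>t+1$. If $r^\epsilon=t+1$, it is a unit times $\Pf(B)$ times the alternating sum of the basis vectors weighted by the maximal minors of $C$.

Now take $\epsilon=\epsilon(\Sigma)$, so that $r^\epsilon\equiv t+1$ and $r^{-\epsilon}\equiv t\pmod2$. The vanishing statement follows. If $r=2t+1$ and $\max\{r^\pm\}>t+1$, the regulator vanishes too, because $\ker(\loc_\Sigma)$ has rank at least two. Otherwise $(r^\epsilon,r^{-\epsilon})=(t+1,t)$. In a basis of eigenvectors, \eqref{reg} is then the product of the determinant for $-\epsilon$ and the alternating sum for $\epsilon$.
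\end{proof}

\subsection{Rigidity}
\begin{definition}
A \emph{Kolyvagin system} is a collection of classes $\xi_n\in\cS(n)$, indexed by the finite subsets of $\cP_k$, such that $\loc_\q\xi_{n\cup\q}=\phi_\q(\loc_\q\xi_n)$ whenever $\q\notin n$.
\end{definition}

\begin{proposition}\label{rigid}
Let $\xi$ be a Kolyvagin system. If $r^+(\emptyset)+r^-(\emptyset)$ is even, then $\xi=0$. If it is odd, there is a unique $d\in\{0,\dots,k\}$ such that $R\xi_n=p^dR\mu_n$ for all $n$.
\end{proposition}
\begin{proof}
Put $\rho(n):=\max\{r^\pm(n)\}$.

\emph{Step 1: the component $\xi_n^\epsilon$ vanishes unless $r^\epsilon(n)$ is odd and $r^{-\epsilon}(n)$ is even.} Take a counterexample $(n,\epsilon)$ with $\rho(n)$ minimal. Choose $\fl\notin n$ such that $\loc_\fl$ is injective on $R\xi_n^\epsilon$, and is non-zero on $\cS^{-\epsilon}(n)[p]$ if this group is non-zero. Then $\xi^{-\epsilon}_{n\cup\fl}\neq0$, and by \eqref{step} the pair $(n\cup\fl,-\epsilon)$ is again a counterexample. As $(r^\epsilon(n),r^{-\epsilon}(n))\neq(1,0)$, we have $\rho(n\cup\fl)<\rho(n)$, a contradiction.

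This settles the even case. In the odd case it shows that $\xi_n\in\cS^{\epsilon(n)}(n)$. Call $n$ a \emph{core} if $\rho(n)=1$, so that $\cS(n)$ is free with basis $\mu_n$. By \eqref{step} and Lemma \ref{cheb}, there are cores contained in $\cL_k$.

\emph{Step 2: if $\xi_{n_0}=0$ for some core $n_0$, then $\xi=0$.} Put $\epsilon:=\epsilon(n_0)$ and induct on the size $j$ of $J:=n\sd n_0$. By induction, every $n'$ with $\#(n'\sd n_0)=j$ satisfies
\begin{equation}\label{ind}
\loc_\q\xi_{n'}=0\ \text{ for all }\q\in n'\sd n_0,\qquad\text{and hence}\qquad\xi_{n'}\in\cS^{(-1)^j\epsilon}(n_0).
\end{equation}
If $j$ is odd, the last group is zero. If $j$ is even, fix $\q\in J$. The groups $\cS^\epsilon(n_0)$ and $\cS^{-\epsilon}(n_0\sd\q)$ are free of rank one. Choose $\fl\notin n\cup n_0$ with $\loc_\fl$ injective on both.

For $\fr\in J$, apply \eqref{ind} to $n'=(n\cup\fl)\sd\fr$. As $\fl\in n'\sd n_0$, we get $\xi_{n'}=0$. Therefore $\xi_{n\cup\fl}$ is locally trivial at every prime of $J$, and so it lies in $\cS^{-\epsilon}((n_0\sd\q)\cup\fl)$. This group is zero by \eqref{step}. Thus $\loc_\fl\xi_n=0$, and $\xi_n=0$.

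Applying Step 2 to the multiples of $\xi$, we see that $\xi_n$ has the same order $p^{k-d}$ at all cores.

\emph{Step 3: conclusion.} We induct on $\rho(n)$, and may assume $\rho(n)\ge2$. Put $\epsilon:=\epsilon(n)$. Let $\lambda\colon\cS^\epsilon(n)\to R$ be non-zero on the $p$-torsion. Realize $\lambda$ as $\loc_\fl$, with $\loc_\fl$ non-zero on $\cS^{-\epsilon}(n)[p]$ if this group is non-zero. Then $\rho(n\cup\fl)<\rho(n)$. By induction and \eqref{muorder}, the elements $\lambda(\xi_n)$ and $\lambda(p^d\mu_n)$ have the same order.

If $r^\epsilon(n)=1$, take $\lambda$ to be an isomorphism and we are done. Otherwise name the two elements $\xi_n,p^d\mu_n$ as $b,b'$, in either order, and suppose that $b'\notin Rb$. Pick $x\in\cS^\epsilon(n)[p]$ outside $Rb$. A group is not a union of two proper subgroups, so some $\lambda$ kills $b$ but neither $b'$ nor $x$. This contradicts the previous paragraph.
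\end{proof}

\subsection{Main theorem}
The rest of the article establishes Theorem \ref{local} and shows that the classes $\kappa_n$ form a Kolyvagin system (Corollary \ref{KS}). We first deduce the main results from these two facts.

Let $d_k$ be the integer attached to $(\kappa_n)$ by Proposition \ref{rigid}, with $d_k:=k$ in the even case. Evaluating at a core contained in $\cL_{k+1}$ gives $d_k=\min\{k,d_{k+1}\}$.

\begin{definition}\label{defdelta}
Kolyvagin's index is $\delta:=\sup_kd_k$. Thus $d_k=\min\{k,\delta\}$.
\end{definition}

Since $\cL_k$ contains cores in the odd case, $\delta$ is finite if and only if one of the classical classes $\kappa_n$, with $n\subseteq\cL_k$, is non-zero for some $k$. Multiplying $\varphi$ by a non-zero integer $m$ adds $\ord_p(m)$ to $\delta$, so finiteness does not depend on the normalization of $\varphi$.

\begin{proof}[Proof of Theorem \ref{thmA}]
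By Corollary \ref{KS}, the class $\cQ_\Sigma$ satisfies the Selmer condition outside $\Sigma$. For $\p\in\Sigma$ we have
\[
\loc_\p\cQ_\Sigma=\phi_\p\big(\loc_\p\cQ_{\Sigma\setminus\{\p\}}\big)\in\HH^1_{\mathrm{tr}}.
\]
This proves (a).

Now let $k$ be large. If $r$ is even, then $\kappa_\Sigma=0$ by Lemma \ref{pfaff} and Proposition \ref{rigid}. If $r$ is odd, then $R\kappa_\Sigma=p^\delta R\mu_\Sigma$. Part (b) follows from the vanishing statement of Lemma \ref{pfaff}. The same lemma gives the formula in (c) modulo $p^k$, with a unit depending on $k$. We conclude by compactness of $\Z_p^\times$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} and Corollary \ref{corC}]
A point of $E(K)$ has trivial image in $\HH^1(K_p,T)$ exactly when it is torsion. By the Gross--Zagier formula \cite{YZZ}, the Heegner point is torsion exactly when $L'(E/K,1)=0$. So the first claim is Theorem \ref{thmA}(a).

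Suppose that $\cQ_\emptyset=0$ and $\cQ_K\neq0$. By (b) we have $\delta<\infty$ and $r\in\{1,3\}$. Part (c) for $\Sigma=\emptyset$ excludes $r=1$. Part (c) for $\Sigma=\{p\}$ then shows that the regulator is non-zero. Conversely, \eqref{sw} gives $\delta<\infty$ by \cite[Theorem A]{Swe}, and (c) applies.

In the situation of the corollary, $r\ge3$. Moreover $\loc_p$ has finite cokernel, because both eigenspaces contain points of infinite order. By (b) and (c), $\cQ_K\neq0$ if and only if $r=3$. The displayed formula is (c), written in the basis $p,\,p\sqrt D$ of $p\Z_{p^2}$.
\end{proof}

\subsection{Local Iwasawa theory}
Fix $\p\in S$. Put $\Phi:=K_\p$ with ring of integers $\cO$, and $\Gamma:=\Gamma_\p$, $\gamma:=\gamma_\p$. Let $\Psi_m$ be the layer of degree $p^m$ in the anticyclotomic $\Gamma$-extension of $\Phi$, with ring of integers $\cO_m$, and set $\Psi_{-1}:=\Phi$. Let $\widehat E$ be the formal group of $E$ over $\Z_p$. Its reduction satisfies $\Fr^2=-p$. Over $\cO$ it carries an action of $\cO$, for which $\Fr$ is semilinear. As $E(\Phi)[p]=0$, the groups $\widehat E(\Psi_m)$ are torsion-free, and so the logarithm is injective on them.

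Choose $\varpi\in\Psi_1$ of valuation $2/p$, and note that $\frac1{p-1}<\frac2p<\frac p{p+1}$. For $m\ge1$ let $\overline E_m$ be the reduction of $\widehat E(\Psi_m)$ modulo $\varpi$. The logarithm identifies the kernel of reduction with $\varpi\cO_m$.

\begin{definition}
Let $\cC$ be the $\Z_p[\![\Gamma]\!]$-module of sequences $z_m\in\widehat E(\Psi_m)$, $m\ge-1$, which satisfy \eqref{zrel} and the congruences $\Fr\bar z_{m+1}=\bar z_m$ for $m\ge1$. For $z\in\cC$, equation \eqref{wildD} shows that the Kummer image of $\partial_kz_{2k}$ descends to a unique class $\kappa(z,k)\in\HH^1(\Phi,E[p^k])$.
\end{definition}

\begin{theorem}\label{local}
There are a $\tau$-stable isotropic complement $\HH^1_{\mathrm{tr}}$ of $\HH^1_f$ in $\HH^1(\Phi,T)$, and an isomorphism $\phi\colon\HH^1_f\to\HH^1_{\mathrm{tr}}$ with $\phi\tau=-\tau\phi$, such that
\[
\kappa(z,k)\equiv\phi(z_{-1})\pmod{p^k}\qquad\text{for all }z\in\cC,\ k\ge1.
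\]
\end{theorem}
Since $\HH^1(\Phi,E[p^k])=\HH^1(\Phi,T)/p^k$, this provides \eqref{locdec} at $\p$, where we take $\phi_\p:=(p+1)\phi$.

\subsubsection{Rubin's decomposition.}
Let $\bH:=\varprojlim_m\HH^1(\Psi_m,T)$. Because $E(\Phi)[p]=0$, this is a free module of rank two over $\Lambda:=\cO[\![\Gamma]\!]$, and $\HH^1(\Psi_m,T)=\bH/(\gamma^{p^m}-1)$. Under this identification, restriction from $\Psi_m$ to $\Psi_{m+1}$ is multiplication by $\nu_{m+1}$.

Say that $v\in\bH$ is \emph{finite} at a character $\chi$ of $\Gal(\Psi_m/\Phi)$ if its $\chi$-component $v_\chi\in\HH^1(\Psi_m,T)\otimes\overline\Q_p$ lies in $\widehat E(\Psi_m)\otimes\overline\Q_p$, that is, if it is killed by the dual exponential. Let $\Xi_0$ be the set of characters of order $p^j$ with $j\ge2$ even. Let $\Xi_1$ be the set of all other characters of finite order, including the trivial one. These are the characters whose conductor is an odd, respectively even, power of $p$. For $e\in\{0,1\}$, let $\bH_e$ be the module of classes which are finite at every $\chi\in\Xi_e$.

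\begin{theorem}[Rubin \cite{Rub}, Burungale--Kobayashi--Ota \cite{BKO1}]\label{bko}
The $\Lambda$-modules $\bH_0$ and $\bH_1$ are free of rank one, and $\bH=\bH_0\oplus\bH_1$.
\end{theorem}
For the translation from local units to Galois cohomology see \cite[Section 2]{BKO2}. The $\chi$-component of $\widehat E(\Psi_m)\otimes_{\Z_p}\overline\Q_p$ has dimension two, so for $\chi\in\Xi_e$ it is spanned by the image of $\bH_e$. Hence:
\begin{equation}\label{transv}
\text{if }v\in\bH_{1-e}\text{ is finite at }\chi\in\Xi_e,\text{ then }v_\chi=0.
\end{equation}

A \emph{tail} of parity $e$ is a sequence $z_m\in\widehat E(\Psi_m)$, indexed by $m=m_0,m_0+2,\dots$ for some $m_0\ge0$ of parity $e$, such that $\nu_{m+2}z_{m+2}=-z_m$. Put
\[
\eta_m:=(\gamma-1)\nu_1\nu_3\cdots\nu_{m-1}\quad(m\text{ even}),\qquad\eta_m:=\nu_2\nu_4\cdots\nu_{m-1}\quad(m\text{ odd}).
\]

\begin{lemma}\label{tails}
For $v\in\bH_e$, the classes $z_m:=(-1)^{\lceil m/2\rceil}\eta_mv\in\HH^1(\Psi_m,T)$ form a tail with $m_0=e$. Every tail of parity $e$ is obtained by truncation from a unique such $v$.
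\end{lemma}
\begin{proof}
The zeros of $\eta_m$ are the characters in $\Xi_{1-e}$ of order at most $p^m$. So $z_m$ is finite at every character, and it lies in the saturated submodule $\widehat E(\Psi_m)$. The trace relation follows from $\eta_{m+2}=\nu_{m+1}\eta_m$.

Conversely, given a tail, factor $\gamma^{p^m}-1=g_mh_m$ with
\[
g_m:=(\gamma^{p^{m_0}}-1)\nu_{m_0+2}\nu_{m_0+4}\cdots\nu_m,\qquad h_m:=\nu_{m_0+1}\nu_{m_0+3}\cdots\nu_{m-1}.
\]
As $g_mz_m=0$ and $\bH$ is free, $z_m=(-1)^{\lceil m/2\rceil}h_mw_m$ for a unique $w_m\in\bH/g_m$. The $w_m$ are compatible and $g_m\to0$, so they define a unique $w\in\bH$. This class is finite at the zeros of every $g_m$, hence on $\Xi_e$ and at all characters of order at most $p^{m_0}$.

By \eqref{transv}, the component of $w$ in $\bH_{1-e}$ vanishes on the infinite set $\Xi_e$, so $w\in\bH_e$. Applying \eqref{transv} again, $w$ vanishes at the zeros of $\eta_{m_0}$. Thus $w=\eta_{m_0}v$ with $v\in\bH_e$, and $\eta_m=\eta_{m_0}h_m$.
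\end{proof}

Taking even and odd terms therefore defines $\Z_p[\![\Gamma]\!]$-linear maps $v_e\colon\cC\to\bH_e$. Let $\bar v_e(z)$ be the image of $v_e(z)$ in $\HH^1(\Phi,T)$. We have $z_1=-v_1(z)$ in $\HH^1(\Psi_1,T)$, and by \eqref{polys}
\[
\partial_kz_{2k}=(\omega_k-p^k)\nu_1\nu_3\cdots\nu_{2k-1}v_0(z)\equiv\nu_1\nu_2\cdots\nu_{2k}\,v_0(z)\pmod{p^k}.
\]
It follows that
\begin{equation}\label{bottom}
z_{-1}=\bar v_1(z),\qquad\kappa(z,k)\equiv\bar v_0(z)\pmod{p^k}.
\end{equation}

\subsubsection{Linking the two parities.}
\begin{lemma}\label{norms}
We have $\Tr(\cO_{m+1})\subseteq p\cO_m$. For $m\ge1$, the map $\Fr$ sends $\overline E_{m+1}$ into $\overline E_m$, and $\nu_{m+1}$ acts on $\overline E_{m+1}$ as $p=-\Fr^2$.
\end{lemma}
\begin{proof}
A character of order $p^j>1$ has conductor $p^{j+1}$. By the conductor-discriminant formula, the different of $\Psi_{m+1}/\Psi_m$ has valuation $1+(p-2)p^{-m-1}>1$. This gives the first claim.

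By Newton's identities, the characteristic polynomial of $x\in\cO_{m+1}$ over $\Psi_m$ is then congruent to $U^p-\mathrm N(x)$ modulo $p$. So $x^p\equiv\mathrm N(x)$, and the conjugates of $x$ have the same elementary symmetric functions as $(x,\dots,x)$ modulo $p$. The $p$-fold sum in $\widehat E$ is a symmetric power series, and the remaining claims follow.
\end{proof}

\begin{proposition}\label{link}
If $\cC\neq0$, then both maps $v_e\colon\cC\to\bH_e$ are bijective.
\end{proposition}
\begin{proof}
Suppose that $v_e(z)=0$. The terms of parity $e$ vanish, so the congruences give $\log z_m\in\varpi\cO_m$ for all $m\ge1$. Since $\log z_m=-\Tr_{\Psi_{m+2}/\Psi_{m+1}}\log z_{m+2}$, Lemma \ref{norms} shows that these logarithms are divisible by every power of $p$. Hence $z=0$.

For surjectivity we need a lifting principle, in the spirit of Coleman's theory. Let $m\ge1$ run over the integers of parity $1-e$, and suppose that $\bar x_m\in\overline E_m$ satisfy $\bar x_m=-p\,\bar x_{m+2}$. We claim that there are unique lifts $x_m\in\widehat E(\Psi_m)$ with
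\begin{equation}\label{weak}
\Tr_{\Psi_{m+2}/\Psi_m}x_{m+2}=-p\,x_m.
\end{equation}
Take arbitrary lifts $w_m$, so that $\varepsilon_m:=\log(w_m+pw_{m+2})\in\varpi\cO_{m+2}$. Any other lifts are given by $\log x_m=\log w_m+\alpha_m$ with $\alpha_m\in\varpi\cO_m$. The operator $\mathsf t:=p^{-2}\Tr_{\Psi_{m+2}/\Psi_m}$ maps $\varpi\cO_{m+2}$ to $\varpi\cO_m$, and \eqref{weak} reads
\[
\alpha_m+p\,\mathsf t(\alpha_{m+2})=-\mathsf t(\varepsilon_m).
\]
As $1+p\,\mathsf t$ is invertible on $\prod_m\varpi\cO_m$, the claim follows.

Let $\cO$ act on $\cC$ in the usual way on the terms of parity $e$, and through its non-trivial automorphism on the others. Then $v_e$ is $\Lambda$-linear, and its image is a non-zero submodule of $\bH_e\cong\Lambda$. Given $v\in\bH_e$, we can therefore find $0\neq f\in\Z_p[\![\Gamma]\!]$ and $z'\in\cC$ with $fv=v_e(z')$.

Let $(z_m)$ be the tail attached to $v$. For $m\ge1$ of parity $1-e$ put $\bar x_m:=\Fr\bar z_{m+1}$. By Lemma \ref{norms} we have $\bar x_m\in\overline E_m$ and $\bar x_m=-p\,\bar x_{m+2}$. Let $x_m$ be the lifts satisfying \eqref{weak}. The points $z'_m$ satisfy \eqref{weak} and lift $f\bar x_m$, so $z'_m=fx_m$ by uniqueness. Hence the point
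\[
\nu_{m+2}x_{m+2}+x_m\in\widehat E(\Psi_{m+1})
\]
is killed by $f$. By \eqref{weak} it is also killed by $\nu_{m+1}$. For large $m$ these two elements are coprime, so the point is torsion, hence zero. Thus $(x_m)_{m\gg0}$ is a tail.

By Lemma \ref{tails} it extends to a tail starting at $1-e$. By \eqref{weak} and descending induction, the extension agrees with $x_m$ for all $m\ge1$. Interleave the two tails, and define the term of index $-1$ by \eqref{zrel}. The term of index $0$ vanishes because $\eta_0=\gamma-1$. For $m\ge1$ of parity $e$ we have
\[
\Fr\bar x_{m+1}=\Fr^2\bar z_{m+2}=-\nu_{m+2}\bar z_{m+2}=\bar z_m.
\]
We have obtained an element of $\cC$ which maps to $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
The image of $\bH_1$ in $\HH^1(\Phi,T)$ is a direct summand of rank two contained in $\HH^1_f$, so it equals $\HH^1_f$. Let $\HH^1_{\mathrm{tr}}$ be the image of $\bH_0$. It is a complement by Theorem \ref{bko}. Lift $\tau$ to the tower. It inverts $\Gamma$ and preserves $\Xi_0$, so $\HH^1_{\mathrm{tr}}$ is $\tau$-stable. The $\Z_p[\![\Gamma]\!]$-valued Tate pairing of two elements of $\bH_0$ vanishes on the infinite set $\Xi_0$, hence identically. So $\HH^1_{\mathrm{tr}}$ is isotropic. It is then dual to $\HH^1_f\cong p\cO$, and its eigenspaces have rank one.

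If $\cC=0$, any isomorphism anticommuting with $\tau$ will do. Otherwise let $\phi$ be the reduction of $v_0\circ v_1^{-1}$ modulo $\gamma-1$. It is an isomorphism by Proposition \ref{link}, and \eqref{bottom} gives the required congruence.

It remains to check the sign. From \eqref{polys} we get $\partial_k(\gamma^{-1})\equiv-\gamma\,\partial_k(\gamma)\pmod{\omega_k}$. The module $\cC$ is stable under $\tau$, and together with \eqref{wildD} this gives $\tau\kappa(z,k)=-\kappa(\tau z,k)$. Since $z\mapsto z_{-1}$ maps $\cC$ onto $\HH^1_f$, we conclude that $\phi\tau=-\tau\phi$.
\end{proof}

\subsection{The Kolyvagin system}

\subsubsection{Local conditions.}
\begin{proposition}\label{away}
The class $\kappa_n$ lies in the Kummer image at every place $v$ of $K$ outside $n$.
\end{proposition}
\begin{proof}
We may assume that $v$ is finite. It is unramified in $K[\fc(n)]$. By \eqref{cocycle}, the image of $\kappa_n$ in $\HH^1(K_v,E)$ is a class of $p$-power order represented by an unramified cocycle with values in $Y_n$. The group $\HH^1(K_v^{\mathrm{unr}}/K_v,E)$ is the cohomology of the component group $\pi_0$ of the N\'eron model \cite[Proposition I.3.8]{Mil}. This settles the case $v\nmid\fN$. If $v\mid\fN^-$, then $v$ splits completely and there is nothing to prove.

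Let $v\mid\fN^+$. It suffices to show that every $y(\fc)$ has trivial image in $\pi_0\otimes\Z_p$ at every place above $v$. Fix $\p\in S$ and $\fc_0$ prime to $\p$, and put $y_j:=y(\fc_0\p^j)$. If $x$ generates a power of the split prime $v$, then $x/\tau x$ has infinite order. So the decomposition group of $v$ is open in $\Gal(K[\fc_0\p^\infty]/K)$. An open subgroup therefore leaves the component maps at all places above $v$ invariant.

For large $j$, the relation $y_j=-\Tr y_{j+2}$ now shows that the component of $y_j$ is $-p$ times that of $y_{j+2}$. As $\pi_0$ is finite, these components vanish. The same relation then gives the vanishing for all $j$, by descending induction.
\end{proof}

\subsubsection{Explicit reciprocity laws.}
\begin{theorem}\label{erl}
For every $\q\in\cP_k$ outside $n$ we have $\loc_\q\kappa_{n\cup\q}=\phi_\q(\loc_\q\kappa_n)$.
\end{theorem}
\begin{proof}
Fix a place of $K^{\mathrm{ab}}$ above $\q$ and put $\theta:=\sum_ss\prod_{\fr\in n}D_\fr$. As $\q$ splits completely in $K[\fc(n)]/K$, the class $\loc_\q\kappa_n$ is the Kummer image of $P_n\in E(K_\q)$.

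Suppose first that $\q=\p\in S$. The points $z_m:=\theta N_\p\,y(\fc(n)\p^{m+1})\in E(\Psi_m)$ satisfy \eqref{zrel}, and they satisfy the Frobenius congruences by Lemma \ref{cong}. The integer $p+1$ kills $E(\F_{p^2})$, so $(p+1)z\in\cC$. Moreover $z_{-1}=(p+1)P_n$ and $\partial_kz_{2k}=P_{n\cup\p}$. Since $p+1$ is a unit in $R$, the claim follows from Theorem \ref{local}.

For $\q=\fl\in\cL_k$ we recall Kolyvagin's computation. Put $y':=\theta\,y(\fc(n)\fl)$, which is defined over a totally ramified extension $L/K_\fl$ with group $\langle\sigma_\fl\rangle$. By Lemma \ref{cong}, $\bar y'=\Fr\bar P_n$. The point $P_{n\cup\fl}=D_\fl y'$ reduces to $\frac12N\fl(N\fl+1)\bar y'$, so it is divisible by $p^k$ in $E(L)$. Locally at $\fl$, the cocycle \eqref{cocycle} therefore factors through $\langle\sigma_\fl\rangle$. At $\sigma_\fl$ its first term has trivial reduction. By \eqref{tameD}, its second term is
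\[
\frac{a_\fl(E)}{p^k}P_n-\frac{N\fl+1}{p^k}\,y',
\]
whose reduction is \eqref{tamephi} for the point $P_n$.
\end{proof}

\begin{corollary}\label{KS}
For every $k\ge1$, the classes $\kappa_n$, indexed by the finite subsets $n\subseteq\cL_k\cup S$, form a Kolyvagin system.
\end{corollary}

\end{document}
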